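\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage,mathtools,mathpazo,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\rb}{\bar\rho}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\half}{\tfrac12}
\newcommand{\ord}{\mathrm{ord}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
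\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\begin{document}

\title{P-adic L-functions for $\GL_{2m}\times\GL_2$ in universal deformation families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_{2m}/\QQ$, of sufficiently regular weight, which has finite slope and satisfies the Panchishkin condition at $p$. We construct a $p$-adic $L$-function for $\Pi\times g$, where $g$ varies over the 3-dimensional universal deformation space of a modular mod $p$ representation. The case $m=1$ is a theorem of Loeffler. We do not assume that $\Pi$ is self-dual.
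\end{abstract}

\maketitle

\section{Introduction}

Loeffler \cite[\S4]{Loe} showed that Hida's $p$-adic Rankin--Selberg $L$-function needs only one of its two modular forms to be ordinary. If $f$ is ordinary, the critical values of $L(f\times g,s)$, for $g$ of smaller weight, are interpolated by a function on the whole deformation space of the mod $p$ representation of $g$. Hao and Loeffler \cite{HL} extended this to any tame level, and a finite-slope version is studied in \cite{Gu}. Loeffler's conjecture predicts the same result when $f$ is replaced by a Panchishkin representation of any even dimension; these are the ``general tensor products'' of \cite[\S3.4]{Loe}. To our knowledge the only construction beyond $\GL_2$ is the one for $\GSp_4$ sketched in \cite[\S5.2]{Loe}, which is based on \cite{LPSZ}. The later papers \cite{Liu,GR} on $\GSp_4\times\GL_2$ concern ordinary or finite-slope forms. All of these constructions use the coherent cohomology of a Shimura variety.

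The purpose of this paper is to replace $f$ by a cuspidal representation $\Pi$ of $\GL_{2m}$, for every $m$. Under a regularity condition on its weight, we construct a meromorphic function on the deformation space which interpolates the critical values of $L(\Pi\times g,s)$, with the factors at $p$ and $\infty$ predicted by Coates and Perrin-Riou \cite{CPR} (Theorem \ref{thm:main}). The formula holds at every critical point where $g$ has weight at least 2 and is irreducible at $p$, which includes all supercuspidal $g$. We ask $\Pi$ to be ordinary only for the parabolic of type $(m,m)$. As in Loeffler's example, $\Pi$ is held fixed. The parts of his conjecture that we do not prove are listed in \S\ref{sect:other}.

We work in Betti cohomology. The value $L(\Pi\times g,s)$ is a factor of the $\GL_{2m+1}\times\GL_{2m}$ period of \emph{two} Eisenstein series, one induced from $\Pi$ and a character, and the other from $g$ and some auxiliary ordinary forms. In \S\ref{sect:eis} we use the $p$-adic Langlands correspondence for $\GL_2(\Qp)$ to show that the second Eisenstein class varies over the deformation space. In \S\ref{sect:period} we choose the first so that the period converges, and show that the period is $p$-adically continuous. The unwanted factors cancel when $\Pi$ is compared with an isobaric sum of ordinary modular forms having the same component at $\infty$, and for that sum Loeffler's theorem applies.

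Several ideas are borrowed. Using Eisenstein classes in these periods goes back to Mahnkopf \cite{Mah}, and periods of two non-cuspidal forms were studied by Ichino and Yamana \cite{IY}. The comparison of two representations with the same component at $\infty$ is the device by which Chen \cite{Che} proves algebraicity results. Our treatment of constant terms follows Harder and Raghuram \cite{HR}. The open-orbit method of $p$-adic interpolation is that of \cite{Jan,Loe2}, and Lemma \ref{lem:peel} is a variant of a theorem of Li, Liu, Su and Sun \cite{LLSS} on principal series.

\section{General tensor products}

\subsection{The universal deformation ring}

Fix a prime $p\ge5$ and an isomorphism $\CC\cong\overline{\QQ}_p$. Let $L/\Qp$ be a finite extension with ring of integers $\cO$; we extend scalars whenever convenient. Put $G_2=\GL_2(\Qp)$ and $\Lambda=\cO[[\Zp^\times]]$. The letter $\chi$ denotes a finite-order Hecke character of $p$-power conductor, and ``almost all'' means all but finitely many.

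Let $\rb$ be a 2-dimensional mod $p$ representation of $\Gamma_\QQ$ as in \cite[\S3.1]{Loe}. Thus it is odd and unramified outside $p$, and it satisfies the following condition, in which $\omega$ is the mod $p$ cyclotomic character.
\begin{itemize}
\item[(R)] It is absolutely irreducible over $\QQ(\zeta_p)$; and if it is reducible at $p$, the ratio of its two characters is not $1$ or $\omega^{\pm1}$.
\end{itemize}
Let $\cR^\circ$ be the product of the universal deformation rings (unramified outside $p$) of the distinct twists $\rb\otimes\omega^i$, and let $\cR=\cR^\circ[1/p]$. By theorems of B\"ockle and Emerton recalled in \emph{loc.cit.}, $\cR$ is a reduced local complete intersection of pure dimension 3.

A \emph{point of type $(k,s)$} is a point $x$ of $\Spec\cR$ with $\rho_x=\rho_g\otimes\chi_{\mathrm{cyc}}^s$, where $g$ is a newform of weight $k\ge2$ and $s\in\ZZ$. Let $\pi_x$ be the cuspidal representation with $L(z+\half,\pi_x)=L(g,z+s)$. Its infinitesimal character is $(s-\half,s-k+\half)$. We call a point \emph{non-ordinary} if its Galois representation is absolutely irreducible at $p$. If $x$ is non-ordinary and $\nu$ is a character in the supercuspidal support of $\pi_{x,p}$, then
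\begin{equation}\label{eq:slope}
\half-s<v_p(\nu(p))<k-s-\half .
\end{equation}
The points of each type are Zariski-dense \cite[\S3.1]{Loe}. Those which are reducible at $p$ lie on twists of finitely many Hida families, a set of dimension 2. So the non-ordinary points of each type are also dense.

Let $\tH^1$ be the summand of the completed cohomology of modular curves of tame level 1, with coefficients in $L$, which contains the classes of the $\pi_x$. Let $\tH_1$ be its continuous dual. The following is a consequence of \cite[Theorem 6.2.13]{Eme}.

\begin{theorem}[Emerton]\label{thm:emerton}
As a topological $\cR$-module, $\tH_1\cong(\prod\cR^\circ)[1/p]$. For each non-ordinary point $y$, the eigenspace $\tH^1[y]$ is a sum of two copies, one for each sign at $\infty$, of the absolutely irreducible Banach representation $\bB(y)$ of $G_2$ attached to $\rho_y|_{\Gamma_{\Qp}}$.
\end{theorem}

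\subsection{The Panchishkin condition}

Let $n=2m$. Let $\Pi$ be a cuspidal automorphic representation of $\GL_n/\QQ$ such that $\Pi\otimes|\det|^{1/2}$ is cohomological. Its infinitesimal character is a list of integers $a_1>\dots>a_n$, with $w=a_i+a_{n+1-i}$ independent of $i$. We assume:
\begin{itemize}
\item[(H1)] $a_i-a_{i+1}\ge2$ for all $i$, and $a_m-a_{m+1}\ge3$.
\item[(H2)] The supercuspidal support of $\Pi_p$ consists of characters $\mu_1,\dots,\mu_n$, with
\[ \sum_{i\le m}v_p(\mu_i(p))=-\sum_{i\le m}a_i,\qquad v_p(\mu_i(p))\le-a_m<-a_{m+1}\le v_p(\mu_j(p))\quad(i\le m<j).\]
\end{itemize}
The equality says that the Newton and Hodge polygons meet at their midpoints. This is the automorphic form of the Panchishkin condition.

We say that the type $(k,s)$ is \emph{critical} if $k-a_m\le s\le-a_{m+1}$. These are the types, with $k\ge2$, at which the conjecture of \cite{Loe} predicts interpolation. The type is \emph{central} if $2s=k-w$, and \emph{right of centre} if $2s>k-w$.

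\begin{definition}
Let $\psi$ be the character of $\Ad/\QQ$ with $\psi_p(p^{-r})=e^{2\pi\mathrm i/p^r}$. For a non-ordinary point $x$ of critical type $(k,s)$, put
\[ L^*(\Pi,x)=L^{(p)}(\half,\Pi\times\pi_x)\prod_{i=1}^m\frac{\mathrm i^{\,2(a_i+s)-k+1}\,\Gamma_\CC(a_i+s)\,\Gamma_\CC(a_i+s-k+1)}{\gamma(\half,\mu_i\times\pi_{x,p},\psi_p)},\]
where $L^{(p)}$ omits the factors at $p$ and $\infty$. For a finite set $S$ of primes other than $p$, define $L_S^*(\Pi,x)$ by also omitting the Euler factors at $S$.
\end{definition}

The $\gamma$-factors are finite and non-zero, by \eqref{eq:slope} and (H2). As $\pi_x$ is unramified outside $p$, there is an element $P_S\in\cR$ which interpolates the inverses of the Euler factors at $S$, so that $L^*_S(\Pi,x)=P_S(x)L^*(\Pi,x)$.

\begin{theorem}[Loeffler, Hao--Loeffler]\label{thm:rank2}
Let $m=1$, and let $\Pi$ be a Tate twist of an ordinary newform whose residual representation satisfies \textup{(R)}. Let $S$ contain the primes dividing its tame level. Then there is an element of $\cR$ whose value at each non-ordinary critical point $x$ is $L_S^*(\Pi,x)$.
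\end{theorem}

\begin{proof}
This is \cite[Theorem A]{HL}, specialised at one member of the Hida family and composed with $\rho\mapsto\rho^*(1)$ and a Tate twist. In the notation there, the Atkin--Lehner pseudo-eigenvalue, the power of $p^{t+1}/\alpha$ and the ratio of the polynomials $P_p$ make up our inverse $\gamma$-factor. We have $\epsilon_p(-1)\mathrm i^{-l-2t}=\mathrm i^{l+2t}$. The remaining factors are either non-zero constants or values of units of $\cR$.
\end{proof}

Our result is the following.

\begin{theorem}\label{thm:main}
Let $m\ge2$, let $\Pi$ satisfy \textup{(H1)} and \textup{(H2)}, and fix a period $\Omega\in\CC^\times$. If $L$ is large enough, the following hold.
\begin{enumerate}[\upshape(i)]
\item There is a unique $\cL\in\Frac\cR$ which is regular at every non-ordinary critical point $x$ and satisfies
\[ \cL(x)=L^*(\Pi,x)/\Omega .\]
\item There is a finite set $S$ such that the polar locus of $P_S\cL$ is stable under twisting by the characters of $1+p\Zp$. In particular, for each such $x$, the function $\chi\mapsto L^*_S(\Pi,x\otimes\chi)/\Omega$ is given by a bounded measure on $\Zp^\times$.
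\end{enumerate}
\end{theorem}

Since $\CC$ has been identified with $\overline\QQ_p$, the choice of $\Omega$ only rescales $\cL$. What matters is that one period serves for all $x$, of all types. We take $\Omega=1$.

\begin{example}
One can take $\Pi=\Sym^{2m-1}f$, for a non-CM ordinary newform $f$ of weight at least 4 \cite{NT}. One can also take a cuspidal product $f\boxtimes h$, where $f$ is ordinary, $h$ has level prime to $p$ and any slope, and the weights satisfy $k_f-3\ge k_h\ge3$. This gives an $f$-dominant triple product $p$-adic $L$-function which is not confined to the self-dual locus.
\end{example}

We shall use two non-vanishing theorems. A Rankin--Selberg $L$-function of unitary cuspidal representations has no zero for $\operatorname{Re}z\ge1$ \cite{JS,Sha}; hence non-central critical values are non-zero. A critical value of the $L$-function of a modular form, twisted by $\chi$, is non-zero for almost all $\chi$ \cite{Roh1}.

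\section{Families of Eisenstein classes}\label{sect:eis}

Let $G=\GL_n$, embedded in the upper left corner of $G'=\GL_{n+1}$. For local representations, $\tau_1\times\dots\times\tau_r$ denotes normalised induction from the \emph{lower} triangular parabolic.

\subsection{Auxiliary choices}\label{sect:aux}

Fix an integer $c$ with $a_{m+1}<c<a_m$. Call a critical type $(k,s)$ \emph{adapted} if $1\le s+c\le k-1$, and let $\cX_c$ be the set of non-ordinary points of adapted type. The type $(2,1-c)$ is adapted. If it is central, then (H1) shows that $(3,1-c)$ is adapted, and this type is not central.

Fix a prime $q\ne p$ at which $\Pi$ is unramified, and a character $\epsilon$ modulo $q$ with $\epsilon^2\ne1$. Put $\eta=\epsilon|\cdot|^c$.

\begin{lemma}\label{lem:Pi0}
There is an isobaric sum $\Pi_0=\Pi_1\boxplus\dots\boxplus\Pi_m$, where $\Pi_i$ is as in Theorem \ref{thm:rank2}, has infinitesimal character $(a_i,a_{n+1-i})$, and $\Pi_i\otimes\epsilon^{-1}$ is unramified at $q$. Given a critical point $x$, we may arrange that $L(\half,\Pi_0\times\pi_x)\ne0$.
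\end{lemma}

\begin{proof}
Take an imaginary quadratic field in which $p$ and $q$ split. Take a Hecke character $\kappa_i$ of infinity type $(a_i,a_{n+1-i})$, unramified at $q$ and at the prime above $p$ of smaller slope. Choose its ramification at the other prime above $p$, and at one further split prime, so that the mod $p$ ratio of $\kappa_i$ to its conjugate is $\omega^{\pm2}$ on inertia at $p$ and is ramified at the further prime. Then $\Pi_i=\epsilon\otimes\Ind\kappa_i$ has the required properties. It keeps them when $\kappa_i$ is multiplied by a finite-order character unramified at these primes. By \cite{Roh2}, applied to the base change of $\pi_x$, some such twist has $L(\half,\Pi_i\times\pi_x)\ne0$.
\end{proof}

We have $\Pi_{0,\infty}\cong\Pi_\infty$, and $\Pi_0$ satisfies (H2). We write $\Xi$ for either of $\Pi$ and $\Pi_0$.

Next choose $\sigma=\sigma_1\boxplus\dots\boxplus\sigma_{m-1}$, where $\sigma_i$ is a twist of an ordinary newform and has infinitesimal character
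\[ (-a_{n+1-i}-\half,\ \tfrac32-a_i).\]
By starting with levels prime to $q$ and twisting by a Dirichlet character, we arrange three things. First, $\sigma\otimes\epsilon^{-1}$ is unramified at $q$. Secondly, wherever $\sigma$ is ramified, its supercuspidal support contains no unramified character. Thirdly, $\sigma_p=\nu_1\times\dots\times\nu_{n-2}$, in order of increasing slope, with every $\mu_i\nu_j$ ramified for both choices of $\Xi$. The value $L(\half,\Xi\times\sigma)$ is a value at $1$ in the unitary normalisation. So it is non-zero, as are its partial versions. It is finite, because of the ramification at $q$.

Finally choose a twist $\pi_0$ of an ordinary newform, unramified at $q$, with the infinitesimal character of a non-central adapted type. It need have no relation to $\rb$. Let $S$ be the set of primes other than $p$ at which one of $\Pi,\Pi_0,\sigma,\pi_0$ is ramified. After twisting $\pi_0$ by any $\chi$ outside a finite set, $\sigma_\ell\times\pi_{0,\ell}$ is irreducible for $\ell\in S\cup\{p\}$, and the numbers $L_S^*(\Xi,\pi_0)$, defined by the same formula as before, are finite and non-zero.

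From now on $\pi$ denotes either $\pi_0$ or $\pi_x$ with $x\in\cX_c$, and we put
\[ \Sigma_\pi=\sigma\boxplus\pi\ \text{ on }G,\qquad \Xi_\chi=\Xi\boxplus\eta\chi\ \text{ on }G'. \]
By our choices and \eqref{eq:slope}, $\sigma_\ell\times\pi_\ell$ is irreducible for $\ell=p$ and at every prime where it is ramified. The infinitesimal character of $\Sigma_\pi^\vee$ interlaces that of $\Xi_\chi$.

\subsection{Cohomology of isobaric sums}

Call an isobaric sum of cuspidal representations $\Sigma_i$ of $\GL_{N_i}$, with $N=\sum N_i$, \emph{nested} if its infinitesimal character $b_1>\dots>b_N$ is that of an algebraic representation $F$, and the part belonging to each $\Sigma_i$ is stable under $b_j\leftrightarrow b_{N+1-j}$. Both $\Sigma_\pi$ and $\Xi_\chi$ are nested. No two summands of a nested sum are twists of one another. So, when the summands are ordered to lie in the closed positive chamber, the Eisenstein series are holomorphic and have non-zero Whittaker coefficient \cite{Sha}. We write $\Sigma$ for this space of Eisenstein series. Its component at $\infty$ is irreducible and generic.

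\begin{lemma}\label{lem:franke}
Let $\Sigma$ be nested, and consider the generalised eigenspace for its Hecke eigenvalues in the cohomology of $\GL_N(\QQ)\backslash\GL_N(\Ad)/\RR_{>0}\SO(N)K$ with coefficients in $F^\vee$. It vanishes in degrees below $\lfloor N^2/4\rfloor$, and the same holds for the faces of the Borel--Serre boundary. In degree $\lfloor N^2/4\rfloor$ it is $H_\infty\otimes\Sigma_{\mathrm f}^K$. Here $H_\infty$ is a line if $N$ is odd, and the sum of one line of each sign if $N$ is even.
\end{lemma}

\begin{proof}
By \cite[Theorem 18]{Fra}, \cite{FS} and \cite{JS}, the eigenspace is the relative Lie algebra cohomology of the automorphic forms with the cuspidal support of $\Sigma$. No residual representation of a Levi subgroup has this support. So Franke's filtration \cite[Theorem 14]{Fra} has one step, and these forms make up $\Ind(\bigotimes\Sigma_i\otimes\Sym\mathfrak a)$, where $\mathfrak a$ is the space of unramified twists modulo the centre. By \cite[III.3.3]{BW}, the cohomology is that of $\bigotimes\Sigma_i$ on the Levi modulo its centre, shifted by the length of a Kostant representative, with the signs of the factors tied together. Since $\Sigma$ is nested, this length is $\half\sum_{i<j}N_iN_j$. The cohomology of $\Sigma_i$ begins in degree $\lfloor N_i^2/4\rfloor$, and at most one $N_i$ is odd. These numbers add up to $\lfloor N^2/4\rfloor$. For a face, use Kostant's theorem and apply the same count to its Levi subgroup.
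\end{proof}

\subsection{Ordinary cohomology}

Let $X$ be the tower of locally symmetric spaces for $G$, of a fixed small tame level which is maximal outside $S$. Cohomology at a compact level which is not open means the direct limit over the open levels containing it. Put $b=m^2$.

Let $P=MU$ be the upper triangular parabolic of type $(m-1,2,m-1)$, and write $M=D\times\GL_2$. Put $U_0=U(\Zp)$ and $t=\diag(p1_{m-1},1_2,p^{-1}1_{m-1})$. Let $D_e$ be the principal congruence subgroup of level $p^e$ in $D$. Let $F_\pi$ be the algebraic representation attached to $\Sigma_\pi$. Then $F_\pi^U=F_D\otimes V_\pi$, where $F_D$ is independent of $\pi$, and $V_\pi$ is the algebraic representation attached to $\pi$. Define
\[ \cH^j=\varinjlim_{J\subset\GL_2(\Zp)}H^j\big(X_{D_eJU_0},F_D^\vee/F_{D,\cO}^\vee\big)^{\ord},\qquad \bH^j=\Hom_\cO(L,\cH^j),\qquad\bH=\bH^b,\]
where ``$\ord$'' is the ordinary part for the optimally normalised Hecke operator of $t$.

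We use Hida's theorems on independence of level and weight \cite{Hid}, \cite[\S2.2]{CN}. They show that the $\cH^j$ are admissible, and are the cohomology of a complex of smooth $G_2$-representations. Thus the $\bH^j$ are admissible unitary Banach representations of $G_2$. The group $D(\Qp)$ acts on their union over $e$. Moreover, the projection $F_\pi^\vee\to(F_\pi^U)^\vee$ induces an isomorphism on ordinary cohomology. So there is a Hochschild--Serre spectral sequence
\begin{equation}\label{eq:HS}
H^i(J,\bH^j\otimes V_\pi^\vee)\Longrightarrow H^{i+j}(X_{D_eJU_0},F_\pi^\vee)^{\ord},
\end{equation}
equivariant for all Hecke operators, including those of $(G_2,J)$.

Write $\Sigma_{\pi,p}=\sigma_+\times\pi_p\times\sigma_-$, with $\sigma_+=\nu_1\times\dots\times\nu_{m-1}$. The ordinary part of $\Sigma_{\pi,p}^{U_0}$ consists of the sections supported on $\overline PU_0$, since all other constituents of the Jacquet module have larger slope. Evaluation at $1$ identifies it with $\sigma_+\otimes\pi_p\otimes\sigma_-$. Fix a non-zero $D_e$-invariant vector $\phi_\sigma\in\sigma_+\otimes\sigma_-$, and take the newvector at each prime other than $p$. We obtain $G_2$-equivariant maps
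\[ E_\pi:H_\infty\otimes\pi_p\otimes V_\pi\longrightarrow\bH .\]

\begin{definition}
Write $E_x=E_{\pi_x}$. Let $\bW\subseteq\bH$ be the closed span of the images of the $E_x$, for $x\in\cX_c$.
\end{definition}

Since $\sigma_+\otimes\sigma_-$ is irreducible, the action of $D(\Qp)$ identifies the spaces $\bW$, and the maps $E_\pi$, for different choices of $e$ and $\phi_\sigma$.

The space $\bW$ is an $\cR$-module. Indeed, dividing the Hecke polynomials of $G$ by those of $\sigma$ gives operators which act on the image of $E_x$ by the Hecke eigenvalues of $x$. By admissibility they generate a compact $\cO$-algebra of endomorphisms of $\bW$. This algebra injects into the product of the residue fields of the $x$, and its image there is that of $\cR^\circ$.

\subsection{The constant term}

\begin{lemma}\label{lem:ct}
For each adapted type there is a continuous $\cR[G_2]$-linear map $\partial:\bW\to\tH^1$ such that, for every $x\in\cX_c$ of this type, $\partial\circ E_x$ is an isomorphism onto the locally algebraic vectors of $\tH^1[x]$.
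\end{lemma}

\begin{proof}
Let $M_Q=\GL_{n-2}\times\GL_2$, with $\GL_{n-2}$ acting on the outer coordinates. Of the two parabolics with this Levi, let $Q=M_QN_Q$ be one for which $\sigma\otimes\pi_x$ lies in the closed positive chamber when $x$ has the given type. The group $N_1=N_Q\cap U$ has dimension $n-2$.

Consider the part of the face of $Q$ indexed by $1\in G(\Ad_{\mathrm f})$. Up to homotopy and a double cover, it is a torus bundle over the product of the spaces for $\GL_{n-2}$ and $\GL_2$. At level $D_eJU_0$, the cohomology of the fibre with $p$-power torsion coefficients is that of $N_1(\Zp)$, which vanishes above degree $n-2$. So the Leray spectral sequence gives an edge map from $\cH^b$ to the cohomology of the base in degree $b-(n-2)=(m-1)^2+1$, with coefficients twisted by $(\det\mathfrak n_1)^{-1}$.

We compute this map on $E_x$. The restriction of the class to the face is represented by the constant term; see \cite{HR}. This is a sum of terms, one for each summand of $\Sigma_{\pi_x}$ placed on the $\GL_2$ factor. By nestedness these terms lie in distinct Kostant constituents of $H^{n-2}(\mathfrak n_Q,F^\vee)$, where $F=F_{\pi_x}$. On them the edge map is induced by
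\[ H^{n-2}(\mathfrak n_Q,F^\vee)\longrightarrow(\det\mathfrak n_1)^{-1}\otimes(F^U)^\vee .\]
By Kostant's description of the extremal cocycles, this map kills all constituents except the one carrying $\sigma\otimes\pi_x$. On that one it is the projection to the $(U\cap M_Q)$-coinvariants. The corresponding term is a multiple of our vector, viewed as a section of $\Ind_Q^G(\sigma\otimes\pi_x)$, and the multiple is non-zero if $x$ has the given type.

It remains to evaluate this section at $1$. Away from $p$, the value of the newvector is the newvector of $\sigma_\ell$ times the spherical vector of $\pi_{x,\ell}$, because the last coordinate belongs to $\GL_{n-2}$. At $p$, we pass from $\overline P$ to $Q$ by the intertwining integral over $N_1(\Qp)$. For $n_1\in N_1$ and $h\in\GL_{n-2}$, the minors defining the big cell $\overline PU$ take the same values at $n_1h$ and at $h$. Hence the ordinary section attached to $\phi_\sigma\otimes v$ has value $\phi\otimes v$ at $1$, where $\phi\in\sigma_p$ is the ordinary section attached to $\phi_\sigma$. At $\infty$, each of the two lines in $H_\infty$ maps to a product of two classes of definite sign, and both signs occur on each factor \cite[III.3.3]{BW}.

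So, up to the twist by $\delta_Q^{1/2}$, the image of $E_x$ consists of products $[\phi]^\pm\otimes[v]^\pm$. The two classes $[\phi]^\pm$ are independent of $x$. They are linearly independent, by Hida's theorems for $\GL_{n-2}$. Take the slant product with a homology class which is non-zero on both, and remove the twist by a power of the cyclotomic character. This defines a continuous map $\partial$ from $\bH$ to the completed cohomology of $\GL_2$ of some tame level. On the dense subspace spanned by the $E_x$ it is $\cR[G_2]$-linear and lands in $\tH^1$, so the same holds on $\bW$.
\end{proof}

\subsection{A control theorem}

We recall some results of Pa\v{s}k\=unas \cite{Pas}; see also \cite{PT}. The category dual to the locally admissible $\cO$-torsion representations of $G_2$ is a product of blocks. Each block has a projective generator $\mathsf P$, which is projective over $\cO[[J]]$ for small open subgroups $J$ \cite{EP}. The ring $\mathsf E=\operatorname{End}\mathsf P$ is finite over its centre $\mathsf Z$, which is Noetherian, and $\mathsf Z[1/p]$ is the generic fibre of a pseudo-deformation ring of $\Gamma_{\Qp}$. Applying $\Hom(\mathsf P,-)$ to the dual gives an exact fully faithful functor $\mathsf m$ from admissible unitary Banach representations in the block to finitely generated $\mathsf E[1/p]$-modules. Simple modules correspond to irreducible representations. So each irreducible representation has a \emph{parameter}, which is a maximal ideal of $\mathsf Z[1/p]$. An absolutely irreducible parameter belongs to just one irreducible representation, the one given by the $p$-adic Langlands correspondence. The others belong to subquotients of unitary principal series. (These results are stated with a fixed central character. As $p$ is odd, this restriction is removed by twisting by a square root of the universal central character, as in \cite[\S6.1]{CEG}.)

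\begin{lemma}\label{lem:pas}
Let $\bB$ be an admissible unitary Banach representation of $G_2$, and let $\theta$ be a character of a commutative algebra of endomorphisms of $\bB$. Let $x\in\cX_c$, put $V=V_{\pi_x}$, and let $\mathfrak s$ be the character of the Bernstein centre on $\pi_{x,p}$. Suppose the generalised eigenspace $H^i(J,\bB\otimes V^\vee)_{\theta,\mathfrak s}$ is non-zero for some $i$. Then $\bB[\theta]$ has an irreducible closed subrepresentation $\bB_0$ with $H^0(J,\bB_0\otimes V^\vee)_{\mathfrak s}\ne0$.
\end{lemma}

\begin{proof}
We may assume that $\bB$ lies in one block. Resolving its dual by finite sums of copies of $\mathsf P$ identifies the dual of $H^i(J,\bB\otimes V^\vee)$ with $\Tor_i^{\mathsf E}(\mathsf m(\bB),\mathsf N)$, where $\mathsf N=(\mathsf P\otimes V)_J$. The module $\mathsf N$ is finitely generated over $\mathsf E[1/p]$, because the cosocle of $\mathsf P$ is dual to an admissible representation. The Bernstein centre acts through $\mathsf N$.

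Choose a maximal ideal $\mathfrak y$ of $\mathsf Z[1/p]$ in the support of the eigenspace. By localisation and Nakayama's lemma, both $\mathsf N/(\mathfrak s,\mathfrak y)$ and $\mathsf m(\bB)/(\theta,\mathfrak y)$ are non-zero. The first has non-zero tensor product with some simple module. So there is an irreducible $\bB_0$ with parameter $\mathfrak y$ and $H^0(J,\bB_0\otimes V^\vee)_{\mathfrak s}\ne0$. The locally algebraic vectors in a subquotient of a unitary principal series have extremal slopes, so \eqref{eq:slope} shows that $\bB_0$ is not such a subquotient. It is therefore the only irreducible representation with parameter $\mathfrak y$. Since $\mathsf m(\bB)/(\theta,\mathfrak y)\ne0$, it embeds in $\bB[\theta]$.
\end{proof}

\begin{proposition}\label{prop:family}
Let $x_0\in\cX_c$, and let $\partial$ be the map of Lemma \ref{lem:ct} for the type of $x_0$. Then the dual map $\partial^*:\tH_1\to\bW^*$ is injective, and its cokernel is killed by a non-zero-divisor $\Delta\in\cR$ with $\Delta(x_0)\ne0$.
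\end{proposition}

\begin{proof}
Let $x\in\cX_c$ and fix a sign. Let $\theta$ be the system of eigenvalues, on the part of $E_x$ of this sign, of the following commuting operators: the unramified Hecke operators, the involution at $\infty$, the projector to the newvector level at $S$, and a Hecke operator of $D$ which projects $(\sigma_+\otimes\sigma_-)^{D_e}$ onto the line through $\phi_\sigma$. The last two operators are independent of $x$ and act as the identity on $\bW$.

Localise \eqref{eq:HS} at $(\theta,\mathfrak s)$, for $J$ small. By Lemma \ref{lem:franke}, the abutment vanishes below degree $b$ and is $\pi_{x,p}^J$ in degree $b$. By Lemma \ref{lem:pas}, the lowest non-zero row has a non-zero term with $i=0$, and this term survives. So the lowest row is $j=b$, and $E_x$ induces an isomorphism
\begin{equation}\label{eq:control}
\pi_{x,p}^J\cong H^0(J,\bH\otimes V_{\pi_x}^\vee)_{\theta,\mathfrak s}.
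\end{equation}
By Lemma \ref{lem:pas} again, the closure of this part of the image of $E_x$ is irreducible. By Lemma \ref{lem:ct} for the type of $x$, it is isomorphic to $\bB(x)$.

It follows that $\bW$ lies in the blocks of the $\rb\otimes\omega^i$, and that $\mathsf Z$ acts on it through the natural map to $\cR$. So $\mathsf m(\ker\partial)$ is a finitely generated $\cR$-module. Suppose its fibre is non-zero at some $x\in\cX_c$ of the same type as $x_0$. Then $(\ker\partial)[x]$ contains an irreducible subrepresentation, which must be $\bB(x)$. By \eqref{eq:control}, its locally algebraic vectors lie in the image of $E_x$. This is impossible, since $\partial\circ E_x$ is injective.

Thus the support of $\mathsf m(\ker\partial)$ misses a dense set of points which includes $x_0$. By prime avoidance, its annihilator contains a non-zero-divisor $\Delta$ with $\Delta(x_0)\ne0$. Then $\Delta$ kills $(\ker\partial)^*=\operatorname{coker}\partial^*$. Finally, by Theorem \ref{thm:emerton}, an element of $\ker\partial^*$ vanishes at all of these points, so it is zero.
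\end{proof}

\section{Periods of two Eisenstein series}\label{sect:period}

\subsection{The local integral at $p$}

In this subsection $G_d=\GL_d(\Qp)$, and $N_d$ is its upper unipotent subgroup. For Whittaker functions $W'$ on $G_{d+1}$ and $W$ on $G_d$, with opposite additive characters, let $Z(W',W)=\int_{N_d\backslash G_d}W'W$, defined by meromorphic continuation. The Whittaker function of a section $f$ of an induced representation is its Jacquet integral $W_f$. We regard $f$ as scalar-valued by means of the Whittaker functional on the Levi.

Let $u_0=1+E_{1,d+1}\in G_{d+1}$ and $w_0=\begin{psmallmatrix}0&1_{d-1}\\-1&0\end{psmallmatrix}\in G_d$. The $G_d$-orbit of $u_0$ in $\overline P_{1,d-1,1}\backslash G_{d+1}$ is open. Its stabiliser is the middle block $G_{d-1}$, which $w_0$ conjugates to the upper left corner of $G_d$.

\begin{lemma}\label{lem:peel}
Let $d\ge2$. Let $\tau$ and $\kappa$ be representations of $G_d$ and $G_{d-1}$ induced from irreducible generic representations, and let $W$ be a $\psi^{-1}$-Whittaker function of $\tau$. If $f\in\mu\times\kappa\times\mu'$ is supported in the open orbit, then
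\[ Z(W_f,W)=\pm\gamma(\half,\mu\times\tau,\psi^{-1})^{-1}\int_{G_{d-1}\backslash G_d}Z\big(w_0h\cdot W,\,f(u_0h)\big)\,dh,\]
with a sign depending only on $\mu$ and $d$.
\end{lemma}

\begin{proof}
Both sides are rational in unramified twists of $\mu,\kappa,\mu'$. Let $\Theta(h)$ be the characteristic function of the condition that the last row of $h$ lie in $p^{-R}\Zp^d$. For large $R$ we have $W_f=\Theta W_f$ on $G_d$. Choose the twists so that the Jacquet integral converges absolutely, and then twist all three by a large power of $|\det|$. With $\Theta$ inserted, the integrals below then converge absolutely.

Unfold the part of the Jacquet integral which lies in $N_d$. What remains is an integral over the last column. Outside a set of measure zero its elements are $\beta u_0\beta^{-1}$, with $\beta=\begin{psmallmatrix}z&0\\ \mathbf y&1_{d-1}\end{psmallmatrix}$. Replacing $h$ by $\beta h$ gives
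\[ Z(W_f,W)=\int_{N_{d-1}\backslash G_d}f(u_0h)I(h)\,dh,\qquad I(h)=\int\mu(z)|z|^{1-d/2}\psi^{-1}(y)\,W(\beta h)\Theta(\beta h)\,d^\times z\,d\mathbf y,\]
where $y$ is the last entry of $\mathbf y$. On the support of $f(u_0h)$, the first row of $h$ lies in a compact set of non-zero vectors. So $\Theta(\beta h)$ is either zero, or confines $y$ to a coset $y_0+\mathfrak b$ of a fractional ideal $\mathfrak b$ which grows with $R$, uniformly in $h$.

Integrate over $y$ first. The remaining integral is the $G_d\times G_1$ zeta integral of \cite[\S2.4]{JPSS} with $d-2$ unipotent variables. Its functional equation \cite[Theorem 2.7]{JPSS} gives
\[ I(h)=\pm\gamma(\half,\mu\times\tau,\psi^{-1})^{-1}\int\mu(z)|z|^{d/2-1}W\big(w_0\diag(z,1_{d-1})h\big)\int_{y_0+\mathfrak b}\psi^{-1}\big(y(1-z^{-1})\big)\,dy\,d^\times z.\]
For large $R$ the inner integral forces $z$ so close to $1$ that the other factors are constant. By Fourier inversion the double integral is then $W(w_0h)$ if $y_0\in\mathfrak b$, and zero otherwise. That is, it equals $W(w_0h)\Theta(h)$. On the support of $f(u_0h)W(w_0h)$ the last row of $h$ is bounded, so $\Theta$ may be dropped.
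\end{proof}

By (H2) we have $\Xi_p=\tau_1\times\tau_2$, with $\tau_1,\tau_2$ irreducible generic representations of $G_m$. Number the $\mu_i$ so that $\tau_1$ is a quotient of $\mu_1\times\dots\times\mu_m$, and similarly for $\tau_2$. Apply the lemma alternately to
\[ \mu_1\times\dots\times\mu_m\times(\eta\chi)_p\times\mu_{m+1}\times\dots\times\mu_n\quad\text{and}\quad\nu_1\times\dots\times\nu_{m-1}\times\pi_p\times\nu_m\times\dots\times\nu_{n-2},\]
removing two outer characters each time. We end with the Hecke integral
\[ Z_\chi(v)=\int_{\Qp^\times}W_v(\diag(a,1))\,(\eta\chi)_p(a)\,d^\times a,\qquad v\in\pi_p. \]

To state the outcome, let $B'$ be the Borel subgroup of $G'$, let $P_0\subset G$ have type $(1,\dots,1,2,1,\dots,1)$, and let $T=\{\diag(a,1)\}\subset\GL_2\subset M$. Multiplying together the matrices $u_0$ and $w_0$ of the successive steps gives $u\in G'(\ZZ)$ such that $uTu^{-1}$ is the middle $\GL_1$ of $G'$, and
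\begin{equation}\label{eq:orbit}
T\backslash G\longrightarrow\overline B{}'\backslash G'\times\overline P_0\backslash G,\qquad h\mapsto(uh,h)
\end{equation}
is an open immersion over $\ZZ$. (The computation of the stabiliser at each step is valid over any ring.) If $f'\otimes f$ is supported in the image, then
\begin{equation}\label{eq:local}
Z(W_{f'},W_f)=\gamma_\Xi(\chi)\prod_{i\le m}\gamma(\half,\mu_i\times\pi_p,\psi^{-1})^{-1}\int_{T\backslash G}f'(uh)\,Z_\chi(f(h))\,dh .
\end{equation}
Here $\gamma_\Xi(\chi)$ collects the signs and the $\gamma$-factors of the characters $\mu_i\nu_j$ and $\nu_j(\eta\chi)_p$. It is independent of $\pi$, and is finite and non-zero for almost all $\chi$.

Let $P'=M'U'\subset G'$ have type $(m,1,m)$. We also need the stabiliser of $(u,1)$ in $\overline P{}'\backslash G'\times\overline P\backslash G$. This point is a pair of flags in general position: $A_1'\subset A_2'\subset\QQ^{n+1}$ of dimensions $m,m+1$, and $A_1\subset A_2\subset\QQ^n$ of dimensions $m-1,m+1$. So $\QQ^n$ is the direct sum of $A_1'\cap\QQ^n$, of $A_1$, of the line $A_2\cap A_2'$, and of the line through the unique $a\in A_2$ with $a+e_{n+1}\in A_1'$. Hence the stabiliser is $G_*\times T$, with $G_*\cong\GL_{m-1}\times\GL_{m-1}$. The group $G_*$ maps trivially to the middle blocks of $M$ and $M'$, isomorphically to $D$, and by standard embeddings to the outer blocks of $M'$.

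\subsection{A relative cohomology class}

We discard the finitely many $\chi$ for which $\Xi_\chi$ is reducible at a prime in $S\cup\{p\}$. For the others we choose a vector in the finite part of $\Xi_\chi$, as follows.
\begin{itemize}
\item Outside $S\cup\{p\}$, take the spherical vector.
\item For $\ell\in S\setminus\{q\}$, take the vector whose Kirillov function on $G(\QQ_\ell)$ is supported on $N_nK_\ell$ and equals $1$ on $K_\ell$, where $K_\ell$ is our tame level for $G$.
\item At $q$, take the projection of the analogous function to the Bernstein block of $G(\QQ_q)$ which contains $\Sigma_{\pi,q}^\vee$. This block has inertial support $(\epsilon^{-1},\dots,\epsilon^{-1},1,1)$.
\item At $p$, let $M_e'$ be the principal congruence subgroup of level $p^e$ in the outer blocks of $M'$, with $e$ large. Take the image of the principal series section $f'_\chi$ which is supported on $\overline B{}'M'_eU'(\Zp)$ and equals $1$ on $M'_eU'(\Zp)$.
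\end{itemize}
The last vector is ordinary for $t'=\diag(p1_m,1,p^{-1}1_m)$, by (H2), with eigenvalue independent of $\chi$. Let $\varphi'_\chi$ be the resulting closed form of degree $b'=m(m+1)$ on the locally symmetric space $X'$ of $G'$, with coefficients in $F'^\vee$, where $F'$ is the algebraic representation attached to $\Xi_\chi$. We use the same Whittaker functions at $\infty$ for both choices of $\Xi$.

Let $Y=G(\QQ)\backslash G(\Ad)/\SO(n)K$. It has dimension $b+b'$, and maps properly to $X'$. A face of the Borel--Serre boundary of $X'$ is indexed by a rational parabolic $R$ and an element $g\in G'(\Ad_{\mathrm f})$. Call it \emph{visible} if $g_q^{-1}Rg_q$ is conjugate, under the level at $q$, to a parabolic containing a Borel subgroup of $G/\QQ_q$. Let $X'_\partial$ be the union of the visible faces. Then $X'^+=X'\cup X'_\partial$ is open in the compactification, and the tower $X'^+$ is stable under $G'(\Ad_{\mathrm f}^q)$. A Siegel set of $G$ is covered by Siegel sets of $G'$ for the $n+1$ Borel subgroups containing that of $G$. So the image of $Y$, translated by any element of $G'(\Qp)$, is relatively compact in $X'^+$. We therefore have pullback maps
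\[ H^*(X'^+,X'_\partial)\longrightarrow H^*_c(Y), \]
with any coefficients.

\begin{lemma}\label{lem:rel}
The form $\varphi'_\chi$ decreases rapidly along $X'_\partial$, and so defines a relative class $[\varphi'_\chi]$. The pairing of its pullback to $Y$ with a class of $\Sigma_\pi$ is given by the usual Euler product of Rankin--Selberg integrals. Both statements hold for any choice of vector at $p$.
\end{lemma}

\begin{proof}
Let $R$ be a maximal parabolic containing the standard Borel subgroup of $G$. One block $\GL_d$ of its Levi lies in $G$. In the constant term along $R$, the cuspidal support of this block is a non-empty set of summands of $\Xi_\chi$. At $q$, the inertial support of each summand either contains $\epsilon$, or consists of $n>2$ unramified characters. So the constant term, restricted to $R(\QQ_q)G(\QQ_q)$, lies in a representation of $G(\QQ_q)$ which has no component in our Bernstein block. Hence it vanishes.

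Thus all constant terms along visible faces vanish, and $\varphi'_\chi$ decreases rapidly along these faces \cite[I.2]{MW}. By Borel's theorem \cite{Bor}, which is local on the compactification, such forms compute relative cohomology, and the cup product on $Y$ is the integral of the product of the forms. In the Fourier expansion along the mirabolic subgroup, each degenerate term is an integral of a constant term along a standard parabolic, at points of $B'(\Ad)G(\Ad)$. These terms vanish, so the integral unfolds exactly as it does for a cusp form.
\end{proof}

For $r\ge e$, put
\[ K'_r=\big\{k\in G'(\Zp)\cap t'^rG'(\Zp)t'^{-r}:\ k\equiv1\bmod p^e,\ k_{m+1,m+1}\equiv1\bmod p^r\big\}.\]

\begin{lemma}\label{lem:lambda}
There are scalars $\beta(\chi)$, non-zero for almost all $\chi$ and zero on any prescribed finite set, such that for every $r\ge e$ the class
\[ \cE_r=\frac1{\#(\ZZ/p^r)^\times}\sum_{\chi\bmod p^r}\beta(\chi)[\varphi'_\chi] \]
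comes from $H^{b'}(X'^+,X'_\partial;F'^\vee_\cO)$ at level $t'^{-r}K'_rt'^r$.
\end{lemma}

\begin{proof}
Take $P'$-ordinary cohomology, with level $M'_e$ on the outer blocks and the universal character of $\Zp^\times$ on the middle block. Hida's independence of level gives an exact triangle $\mathsf C_{\mathrm{rel}}\to\mathsf C\to\mathsf C_\partial$ of perfect complexes of $\Lambda$-modules, for the pair, for $X'^+$ and for $X'_\partial$. At almost all $\chi$, their cohomology is locally free and commutes with specialisation.

The unramified Hecke eigenvalues of $\Xi_\chi$ are values of elements of $\Lambda$. So some Hecke operator $T_1$ with coefficients in $\Lambda$ specialises, at almost all $\chi$, to a non-zero multiple of the projector onto their generalised eigenspace, in all three complexes. For $\ell\in S$, the $\Xi_{\chi,\ell}$ form a generically irreducible algebraic family in the parameter $\chi_\ell(\ell)$, which is the value of an element of $\Lambda$. Our vectors vary algebraically, since the Kirillov subspace is functorial \cite[\S3]{BZ}. At $p$, the ordinary part is a twist of the fixed irreducible representation $\tau_1\otimes\tau_2$. So by Lemma \ref{lem:franke} there is a further Hecke operator with coefficients in $\Lambda$ which, for almost all $\chi$, maps the eigenspace in degree $b'$ onto the line through the class of $\varphi'_\chi$. We thus find an element of $H^{b'}(\mathsf C)$ which specialises to a generator of this line for almost all $\chi$.

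Its image in $H^{b'}(\mathsf C_\partial)$ is torsion, by Lemma \ref{lem:rel}. Multiply by a non-zero-divisor to kill this image, lift to $H^{b'}(\mathsf C_{\mathrm{rel}})$, and apply $T_1$. Covering $X'_\partial$ by the closures of its faces, we see from Lemma \ref{lem:franke} that the eigenspace in $H^{b'-1}(X'_\partial)$ is zero. So the lift specialises to a non-zero multiple of $[\varphi'_\chi]$ for almost all $\chi$. Finally, multiply by a non-zero-divisor of $\Lambda$ vanishing at the exceptional and the prescribed $\chi$. The image of the result at level $r$ has the stated form.
\end{proof}

\subsection{Continuity of the period}

By interlacing, $F'\otimes F_\pi$ contains a non-zero $G$-invariant vector $\vartheta_\pi$. The component of $(u\otimes1)\vartheta_\pi$ in $F'^{U'}\otimes F_\pi^U$ is non-zero, since otherwise the associated section on the product of flag varieties would vanish on the open orbit. It is invariant under $G_*\times T$. Since the branching from $\GL_m$ to $\GL_{m-1}$ is multiplicity-free, it equals $\vartheta_D\otimes\xi_\pi$, where $\vartheta_D\in F'^{U'}\otimes F_D$ is an integral vector independent of $\pi$, and $\diag(a,1)$ acts on $\xi_\pi\in V_\pi$ by $a^{-c}$.

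Let $\pi_p^\chi$ be the subspace of $\pi_p$ on which $T(\Zp)$ acts by $\chi_p^{-1}$.

\begin{proposition}\label{prop:period}
There is a continuous linear form $\lambda_\Xi$ on $\bH$ such that, for all $\pi$ and $\chi$, all $\mathsf h\in H_\infty$ and all $v\in\pi_p^\chi$,
\[ \lambda_\Xi\big(E_\pi(\mathsf h\otimes v\otimes\xi_\pi)\big)=A_\Xi(\chi)\cdot L_S^*(\Xi,\pi)\cdot C_\pi(\mathsf h\otimes v).\]
Here $A_\Xi(\chi)$ is independent of $\pi$, and is non-zero for almost all $\chi$. The linear form $C_\pi$ is independent of $\Xi$. For $\mathsf h$ outside two lines, and almost all $\chi$, the restriction of $C_\pi(\mathsf h\otimes-)$ to $\pi_p^\chi$ is a non-zero multiple of $Z_\chi$.
\end{proposition}

\begin{proof}
We are free to choose $\phi_\sigma$. Take the section supported on $\overline B_DD_e$ which equals $1$ on $D_e$, where $B_D$ is the Borel subgroup of $D$. Let $f_v\in\Sigma_{\pi,p}$ be the ordinary section attached to $\phi_\sigma\otimes v$. Put
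\[ \Gamma_r=t^rG(\Zp)t^{-r}\cap u^{-1}K'_ru. \]
These groups decrease, and their intersection lies in $G_*$. It follows that $t^{-r}\Gamma_rt^r$ is eventually contained in any given open subgroup containing $D_eU_0$, and that $\vartheta_D$ is eventually $\Gamma_r$-invariant modulo any given power of $p$.

\emph{Definition of $\lambda_\Xi$.} Let $y\in\cH^b$. For large $r$, translate $\cE_r$ by $u^{-1}t'^r$ and $y$ by $t^r$, and pull both back to $Y$ at level $\Gamma_r$. Project the coefficients of the first class to $(F'^{U'})^\vee$ modulo $p^r$. Pair the coefficients by $\vartheta_D$, and integrate the cup product. Finally, divide by the $r$-th powers of the unit eigenvalues of $t'$ and $t$ on our ordinary vectors, which are independent of $\chi$ and $\pi$. This gives $\lambda_r(y)\in L/\cO$, of order bounded independently of $r$. The limit of the $\lambda_r$ along an ultrafilter is a homomorphism $\cH^b\to L/\cO$. Applying $\Hom_\cO(L,-)$ gives $\lambda_\Xi$.

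\emph{Comparison with classical periods.} On the lattices $F'^\vee_\cO$ and $F^\vee_{\pi,\cO}$, the normalised actions of $t'^r$ and $t^r$ are congruent modulo $p^r$ to the projections to $(F'^{U'})^\vee$ and $(F_\pi^U)^\vee$. Let $f'_{\chi,r}$ and $f_{v,r}$ be the translates $u^{-1}t'^rf'_\chi$ and $t^rf_v$, scaled to have values $1$ and $v$ at $u$ and $1$ respectively. Let $\mathcal P_r(\chi)$ be the adelic period of the two classes with these components at $p$, the coefficients being paired by $\vartheta_\pi$. Then the left side of the formula in the proposition is the limit, along the ultrafilter, of
\begin{equation}\label{eq:sum}
\frac1{\vol(\Gamma_r)\,\#(\ZZ/p^r)^\times}\sum_{\chi'\bmod p^r}\beta(\chi')\,\mathcal P_r(\chi').
\end{equation}

\emph{The integral at $p$.} A point in the support of $f'_{\chi',r}\otimes f_{v,r}$ is congruent to $(u,1)$ modulo $p^e$. As \eqref{eq:orbit} is an open immersion over $\ZZ$, the point is $(uh,h)$ for some $h\equiv1\bmod p^e$. The two support conditions then force $h\in T(\Zp)\Gamma_r$. For large $r$ both sections are $\Gamma_r$-invariant, and $T\cap\Gamma_r=1+p^r\Zp$. So, giving $T(\Zp)$ volume 1, the integral in \eqref{eq:local} equals
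\[ \vol(\Gamma_r)\,\#(\ZZ/p^r)^\times\,Z_{\chi'}(v).\]
This vanishes unless $\chi'=\chi$, and it cancels the denominator in \eqref{eq:sum}. Thus \eqref{eq:sum} is independent of $r$ for large $r$.

\emph{The other places.} By Lemma \ref{lem:rel}, the primes outside $S\cup\{p\}$ contribute the product of the partial $L$-values
\[ L(\half,\Xi\times\sigma)\,L(\half,\sigma\otimes\eta\chi)\cdot L(\half,\Xi\times\pi)\cdot L(\half,\pi\otimes\eta\chi).\]
Each $\ell\in S$ contributes a volume times the value at $1$ of the new Whittaker function of $\Sigma_{\pi,\ell}$, which is non-zero. The place $\infty$ contributes a linear form in $\mathsf h$, which depends only on $\Pi_\infty$, $\Sigma_{\pi,\infty}$ and $(\eta\chi)_\infty$. It is non-zero by \cite[Theorem 1.6(b)]{JLS}, which asserts that the archimedean modular symbol is non-zero for all irreducible generic cohomological representations with interlacing weights, tempered or not.

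Let $A_\Xi(\chi)$ be the product of $\beta(\chi)$, of $\gamma_\Xi(\chi)$, of the first two $L$-values, and of the constant normalising the Whittaker coefficient of $\varphi'_\chi$. (We take $\beta(\chi)=0$ where $\gamma_\Xi(\chi)$ is undefined.) The third $L$-value and the $\gamma$-factors in \eqref{eq:local} give $L_S^*(\Xi,\pi)$, up to a non-zero factor independent of $\Xi$. Everything else is independent of $\Xi$, and makes up $C_\pi$. The non-vanishing statements follow from \S\ref{sect:aux} and \cite{Roh1}.
\end{proof}

\section{P-adic L-functions for $\GL_{2m}\times\GL_2$}

We now prove Theorem \ref{thm:main}.

\subsection{Removing the factors $A_\Xi$}

Let $v_0\in\pi_{0,p}$ be the ordinary vector, and $\alpha$ its $U_p$-eigenvalue. For a function $\phi$ on $(\ZZ/p^r)^\times$, put
\[ v_\phi=\alpha^{-r}\sum_a\phi(a)\begin{psmallmatrix}p^r&a\\0&1\end{psmallmatrix}v_0 .\]
This is independent of $r$. By ordinarity, the operators $\alpha^{-r}\begin{psmallmatrix}p^r&a\\0&1\end{psmallmatrix}^{-1}$ on $V_{\pi_0}$ are uniformly bounded. Since $\bH$ is unitary, it follows that $\phi\mapsto\lambda_\Xi(E_{\pi_0}(\mathsf h\otimes v_\phi\otimes\xi_{\pi_0}))$ is a bounded measure. If $\phi$ is $\chi_p$ times a suitable fixed character, then $v_\phi\in\pi_{0,p}^\chi$; and for almost all $\chi$, $Z_\chi(v_\phi)$ is a non-zero multiple of a Gauss sum. Choose $\mathsf h$ outside the two exceptional lines, and divide by the constant $L^*_S(\Xi,\pi_0)$. We obtain non-zero-divisors $\mathsf a_\Xi\in\Lambda[1/p]$ with
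\[ \mathsf a_\Xi(\chi)=A_\Xi(\chi)B(\chi),\]
where $B(\chi)$ is independent of $\Xi$.

Let $\Lambda$ act on $\bW$ through $T(\Zp)$, normalised so that it acts on $E_x(H_\infty\otimes\pi_{x,p}^\chi\otimes\xi_{\pi_x})$ by evaluation at $\chi$. This is possible because the weight of $\xi_{\pi_x}$ does not depend on $x$. Put $\lambda=\mathsf a_{\Pi_0}\lambda_\Pi$ and $\lambda_0=\mathsf a_\Pi\lambda_{\Pi_0}$. Proposition \ref{prop:period} gives, for all $x\in\cX_c$,
\begin{equation}\label{eq:compare}
L_S^*(\Pi_0,x)\,\lambda=L_S^*(\Pi,x)\,\lambda_0\quad\text{on }E_x(H_\infty\otimes\pi_{x,p}\otimes\xi_{\pi_x}).
\end{equation}
Moreover, $\lambda_0$ is non-zero on this space if $L_S^*(\Pi_0,x)\ne0$.

\subsection{The ratio}\label{sect:ratio}

By Theorem \ref{thm:rank2}, applied to each $\Pi_i$, there is an element $\cL_0\in\cR$ which interpolates $L_S^*(\Pi_0,x)$. Both $\cL_0$ and $P_S$ are non-zero-divisors, since they do not vanish at the non-ordinary points of type $(2,-a_{m+1})$, which is right of centre.

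Let $x_0\in\cX_c$, and take $\partial$ and $\Delta$ as in Proposition \ref{prop:family}. Then $\Delta\lambda=\partial^*\zeta$ and $\Delta\lambda_0=\partial^*\zeta_0$ for unique $\zeta,\zeta_0\in\tH_1$. By Theorem \ref{thm:emerton} we may regard these as vectors with entries in $\cR$. If $x\in\cX_c$ and $\Delta(x)\ne0$, then $\partial\circ E_x$ is injective, so its image is dense in $\tH^1[x]$.

Suppose that $x$ has type $(2,1-c)$ and that $\Delta(x)\cL_0(x)\ne0$. Then $\xi_{\pi_x}$ spans $V_{\pi_x}$. So \eqref{eq:compare} shows that
\[ \zeta_0(x)\ne0,\qquad\cL_0(x)\,\zeta(x)=L_S^*(\Pi,x)\,\zeta_0(x).\]
These points are dense and $\cR$ is reduced, so all $2\times2$ minors of $(\zeta,\zeta_0)$ vanish. Hence $\zeta=\cQ\zeta_0$ for some $\cQ\in\Frac\cR$, and $\cQ$ is regular wherever $\zeta_0$ does not vanish. It is determined by its values at the points just considered, so it does not depend on $x_0$.

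If $\cL_0(x_0)\ne0$, then $\lambda_0$ is non-zero on the space in \eqref{eq:compare} for $x=x_0$. So $\zeta_0(x_0)\ne0$, the function $\cQ$ is regular at $x_0$, and $\lambda=\cQ(x_0)\lambda_0$ on the image of $E_{x_0}$. Comparing this with \eqref{eq:compare} gives $\cQ(x_0)\cL_0(x_0)=L_S^*(\Pi,x_0)$. We have proved the following.

\begin{proposition}\label{prop:Lc}
The function $\cL_c=\cQ\cL_0/P_S$ is regular, with value $L^*(\Pi,x)$, at every $x\in\cX_c$ such that $\cL_0(x)P_S(x)\ne0$.
\end{proposition}

\subsection{The interpolation formula}

By the density of the points of type $(2,1-c)$, the function $\cL_c$ does not depend on the auxiliary choices. If $c+1<a_m$, then the type $(3,1-c)$ is adapted to both $c$ and $c+1$, so $\cL_c=\cL_{c+1}$. Let $\cL$ be the common value of the $\cL_c$.

Let $x$ be a non-ordinary point of critical type $(k,s)$. This type is adapted to $c=1-s$. Suppose first that it is central or right of centre. The local factors of $L(z,\Xi\times\pi_x)$ away from $p$ are then finite at $z=\half$, since up to twist $\pi_x$ is tempered and $\Xi$ is generic and unitary. Choose $\Pi_0$ as in the last sentence of Lemma \ref{lem:Pi0}. Then $\cL_0(x)P_S(x)\ne0$, and Proposition \ref{prop:Lc} applies to $x$.

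For the remaining points we use the functional equation. Let $x^*$ be the point $\rho_x^*(1)$, so that $\pi_{x^*}=\pi_x^\vee$. The hypotheses also hold for $\Pi^\vee$ and $\rb^*(1)$. The central character of $\pi_{x,p}$ takes the value $(-1)^k$ at $-1$, so the complex functional equation reads
\[ L^*(\Pi,x)=(-1)^m\prod_{\ell\ne p}\varepsilon(\half,\Pi_\ell\times\pi_{x,\ell},\psi_\ell)\cdot L^*(\Pi^\vee,x^*).\]
Since $\pi_{x,\ell}$ is unramified, the product is the value at $x$ of a unit of $\cR$. By density, the functions $\cL$ for $\Pi$ and $\Pi^\vee$ satisfy the same relation. So regularity and interpolation at $x$ follow from those at $x^*$. Uniqueness is clear, and part (i) of the theorem is proved.

\subsection{Poles}

Keep all the choices of \S\ref{sect:ratio}, and write $\Delta\lambda_{\Pi_0}=\partial^*\zeta_1$, so that $\zeta_0=\mathsf a_\Pi\zeta_1$. Since $\chi_p(p)=1$, all the forms $Z_\chi$ are eigenvectors of $\diag(p,1)$ with the same eigenvalue. By the density of the points of type $(2,1-c)$, it follows that $\zeta_1$ is an eigenvector of $\diag(p,1)$.

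Let $Z_0$ be the nowhere dense closed set of points $y$ at which $\zeta_1$ vanishes or $\rho_y$ is not absolutely irreducible at $p$. Let $y\notin Z_0$. By Colmez's construction \cite{Col}, $\bB(y)^*$ is the inverse limit along $\psi$ of a lattice in an irreducible \'etale $(\varphi,\Gamma)$-module, with $p$ inverted. So an eigenspace of $\diag(p,1)$ in $\bB(y)^*$ embeds in the Iwasawa cohomology of a 2-dimensional absolutely irreducible representation of $\Gamma_{\Qp}$. This module is torsion-free over $\Lambda[1/p]$, because the representation has no invariants over $\Qp(\zeta_{p^\infty})$. Hence $\zeta_0(y)\ne0$, and $P_S\cL=\cQ\cL_0$ is regular at $y$.

The set $Z_0$ was defined without using $\lambda_\Pi$. For almost all finite-order characters $\chi_1$ of $1+p\Zp$, the same auxiliary choices serve for $\Pi\otimes\chi_1$, whose $p$-adic $L$-function is the twist of that of $\Pi$ by $\chi_1$. So almost all such twists of the polar locus of $P_S\cL$ lie in $Z_0$. Let $Z$ be a component of this locus. It has codimension 1, since $\cR$ is Cohen--Macaulay. The finite-order characters are Zariski-dense, so the closure of the union of all twists of $Z$ by characters of $1+p\Zp$ lies in $Z_0$. This closure is irreducible and contains $Z$, so it equals $Z$.

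Thus the polar locus is stable under these twists. By part (i) it misses the points $x\otimes\omega^i$, so it misses every twist of $x$ by a character of $\Zp^\times$. The pullback of $P_S\cL$ to this family of twists therefore lies in $\Lambda[1/p]$. This completes the proof of Theorem \ref{thm:main}.\qed

\section{Other cases}\label{sect:other}

Theorem \ref{thm:main} falls short of the full conjecture of \cite{Loe} for automorphic $V_1$ in the following ways.

\subsection{The hypotheses on $\Pi$}
We use (H1) to choose $\sigma$ and $\pi_0$ so that their Rankin--Selberg values against $\Pi$ are not central. Without it, the method needs non-vanishing results for central values which we do not have. The assumption that $\Pi_p$ has finite slope enters through Lemma \ref{lem:peel}.

\subsection{The missing points}
We prove nothing at points of weight 1, which do not contribute to Betti cohomology. Nor do we treat points which are reducible at $p$, where the proof of Lemma \ref{lem:pas} does not apply.

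\subsection{Denominators and periods}
We have not excluded poles along divisors which are stable under twisting and contain no non-ordinary critical point. We have not identified a canonical period $\Omega$. We have also not let $\Pi$ vary in a family, as is possible when $m=1$.

\begin{thebibliography}{LPSZ}

\bibitem[BZ]{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'ENS \textbf{10} (1977).

\bibitem[Bor]{Bor} A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. \textbf{14} (1981).

\bibitem[BW]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem[CEG+]{CEG} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\=unas and S.~W. Shin, \emph{Patching and the $p$-adic Langlands program for $\GL_2(\Qp)$}, Compos. Math. \textbf{154} (2018).

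\bibitem[CN]{CN} A.~Caraiani and J.~Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

\bibitem[Che]{Che} S.-Y. Chen, \emph{Algebraicity of ratios of Rankin--Selberg $L$-functions and its application to Deligne's conjecture for symmetric power $L$-functions}, arXiv:2205.15382.

\bibitem[CPR]{CPR} J.~Coates and B.~Perrin-Riou, \emph{On $p$-adic $L$-functions attached to motives over $\QQ$}, Adv. Stud. Pure Math. \textbf{17} (1989).

\bibitem[Col]{Col} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Qp)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

\bibitem[Eme]{Eme} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_2/\QQ$}, preprint, 2011.

\bibitem[EP]{EP} M.~Emerton and V.~Pa\v{s}k\=unas, \emph{On the effaceability of certain $\delta$-functors}, Ast\'erisque \textbf{331} (2010).

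\bibitem[Fra]{Fra} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'ENS \textbf{31} (1998).

\bibitem[FS]{FS} J.~Franke and J.~Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. \textbf{311} (1998).

\bibitem[GR]{GR} A.~Graham and R.~Rockwood, \emph{Nearly higher Coleman theory and $p$-adic $L$-functions for $\GSp(4)\times\GL(2)$ and $\GSp(4)\times\GL(2)\times\GL(2)$}, arXiv:2411.04559.

\bibitem[Gu]{Gu} H.~Gu, \emph{Towards a finite-slope universal Rankin--Selberg $p$-adic $L$-function}, arXiv:2512.01184.

\bibitem[HL]{HL} Z.~Hao and D.~Loeffler, \emph{$P$-adic Rankin--Selberg $L$-functions in universal deformation families and functional equations}, arXiv:2405.12611.

\bibitem[HR]{HR} G.~Harder and A.~Raghuram, \emph{Eisenstein cohomology for $\GL_N$ and the special values of Rankin--Selberg $L$-functions}, Ann. of Math. Stud. \textbf{203} (2020).

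\bibitem[Hid]{Hid} H.~Hida, \emph{Control theorems of $p$-nearly ordinary cohomology groups for $\operatorname{SL}(n)$}, Bull. Soc. Math. France \textbf{123} (1995).

\bibitem[IY]{IY} A.~Ichino and S.~Yamana, \emph{Periods of automorphic forms: the case of $\GL_{n+1}\times\GL_n$}, Compos. Math. \textbf{151} (2015).

\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. \textbf{105} (1983).

\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. \textbf{103} (1981).

\bibitem[Jan]{Jan} F.~Januszewski, \emph{Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values}, arXiv:1708.02616.

\bibitem[JLS]{JLS} Y.~Jin, D.~Liu and B.~Sun, \emph{Archimedean period relations for Rankin--Selberg convolutions}, Adv. Math. \textbf{478} (2025); arXiv:2412.18805.

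\bibitem[LLSS]{LLSS} J.-S. Li, D.~Liu, F.~Su and B.~Sun, \emph{Rankin--Selberg convolutions for $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ for principal series representations}, Sci. China Math. \textbf{66} (2023).

\bibitem[Liu]{Liu} Z.~Liu, \emph{$p$-adic $L$-functions for $\GSp(4)\times\GL(2)$}, arXiv:2308.08533.

\bibitem[Loe]{Loe} D.~Loeffler, \emph{$P$-adic $L$-functions in universal deformation families}, Ann. Math. Qu\'e. \textbf{47} (2023); section numbers refer to arXiv:2003.13738v1.

\bibitem[Loe2]{Loe2} D.~Loeffler, \emph{Spherical varieties and norm relations in Iwasawa theory}, J. Th\'eor. Nombres Bordeaux \textbf{33} (2021).

\bibitem[LPSZ]{LPSZ} D.~Loeffler, V.~Pilloni, C.~Skinner and S.~L. Zerbes, \emph{Higher Hida theory and $p$-adic $L$-functions for $\GSp_4$}, Duke Math. J. \textbf{170} (2021).

\bibitem[Mah]{Mah} J.~Mahnkopf, \emph{Cohomology of arithmetic groups, parabolic subgroups and the special values of $L$-functions on $\GL_n$}, J. Inst. Math. Jussieu \textbf{4} (2005).

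\bibitem[MW]{MW} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[NT]{NT} J.~Newton and J.~Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES \textbf{134} (2021).

\bibitem[Pa\v{s}]{Pas} V.~Pa\v{s}k\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES \textbf{118} (2013).

\bibitem[PT]{PT} V.~Pa\v{s}k\=unas and S.-N. Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Qp)$}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[Roh1]{Roh1} D.~Rohrlich, \emph{$L$-functions and division towers}, Math. Ann. \textbf{281} (1988).

\bibitem[Roh2]{Roh2} D.~Rohrlich, \emph{Nonvanishing of $L$-functions for $\GL(2)$}, Invent. Math. \textbf{97} (1989).

\bibitem[Sha]{Sha} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981).

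\end{thebibliography}

\end{document}
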